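\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremnoname}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bHbar}{{\overline{\bH}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\FH}{\widehat{F}_{\bH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mubar}{\overline{\mu}}
\newcommand{\nubar}{\overline{\nu}}
\newcommand{\wt}{\mathrm{wt}}
\renewcommand{\phi}{\varphi}

\title{Systems of equations for varieties determined by groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bH$ be a variety of finite groups and $\bHbar$ the variety of finite semigroups with no subgroup outside $\bH$. Van Gool and Steinberg proved that $\bHbar$ has decidable pointlikes if $\bH$ is decidable. We prove that $\bHbar$ is then hyperdecidable. We also prove that arbitrary systems of word equations with regular constraints are decidable over $\bHbar$ exactly when equations are decidable in free pro-$\bH$ groups, and that decidability of $\bH$ does not suffice for this. Finally, we show that the variety of aperiodic semigroups is completely $\kappa$-tame.
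\end{abstract}

\maketitle

\section{Introduction}
Many algorithmic questions about a variety $\V$ of finite semigroups take the following form. One is given finitely many word equations, and a regular language for each variable. One asks whether, for every homomorphism to a semigroup in $\V$, words can be chosen from these languages whose images satisfy the equations. By compactness, this is a question about solvability in a free pro-$\V$ semigroup.

The system $x_1=\dots=x_n$ gives the problem of computing pointlike sets, and for $n=2$ the separation problem for regular languages~\cite{Alm99a}. The next case is that of the system attached to a finite directed graph, with an equation $x_px_e=x_q$ for each edge $e\colon p\to q$. Ash~\cite{Ash91} solved it for the variety of all finite groups. Almeida~\cite{Alm99b} called $\V$ \emph{hyperdecidable} if such systems are decidable, and used this property to decide semidirect products. Almeida and Steinberg~\cite{AS00} then introduced $\kappa$-\emph{tameness}, whose main requirement is that a solvable graph system has a solution built from letters by multiplication and $(\omega-1)$-powers. If the same holds for all finite systems, then $\V$ is \emph{completely} $\kappa$-tame. Complete tameness is known for a few varieties, among them abelian groups~\cite{AD05} and $\mathcal R$-trivial semigroups~\cite{ACZ07}; see~\cite{Alm25} for a recent list.

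For the variety $\bA$ of aperiodic semigroups, Henckell~\cite{Hen88} computed the pointlike sets. Idempotent pointlikes, stable pairs and triples, which correspond to special graphs, are also decidable, by work of Henckell and of Henckell, Rhodes and Steinberg~\cite{HRS10b}. Almeida, Costa and Zeitoun~\cite{ACZ17} proved $\kappa$-reducibility for pointlikes and idempotent pointlikes. Rhodes announced in 1998 that $\bA$ is $\kappa$-tame for graph systems, but the manuscripts were later withdrawn; see~\cite{AC18}. We know of no proof that $\bA$ is even hyperdecidable.

If $\bH$ is a variety of finite groups, then $\bHbar$ consists of the finite semigroups that have only subgroups from $\bH$. Thus $\bA$ arises from the trivial variety. Extending~\cite{Hen88,HRS10a}, van Gool and Steinberg~\cite{GS19} proved that $\bHbar$ has decidable pointlikes if and only if $\bH$ has decidable membership. Henckell's theorem has also been extended to star-free closures by Place and Zeitoun~\cite{PZ19}. These results concern the system $x_1=\dots=x_n$. We treat all systems.

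\begin{theoremnoname}
Let $\bH$ be a variety of finite groups.
\begin{enumerate}
\item $\bHbar$ is hyperdecidable if and only if $\bH$ has decidable membership.
\item Solvability of finite systems of word equations with regular constraints is decidable over $\bHbar$ if and only if solvability of finite systems of equations is decidable in the free pro-$\bH$ groups of finite rank.
\item The conditions in \textup{(2)} fail for some decidable $\bH$.
\item $\bA$ is completely $\kappa$-tame.
\end{enumerate}
\end{theoremnoname}

Part (1) contains the decidability theorem of~\cite{GS19}, which we do not use. Part (3) shows that (1) cannot be extended to all systems without a further hypothesis, and (2) identifies that hypothesis. It holds, for example, for every decidable variety of abelian groups. We do not determine whether it holds for the variety of all finite groups or of all finite solvable groups.

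The proof divides the alphabet as $A=B\sqcup C$ and cuts a solution into blocks from $B^+C^+$. A system then splits into three independent systems: one over $B$, one over $C$, and one over a new alphabet of blocks. This decomposition of words, and the induction that goes with it, come from Wilke~\cite{Wil99} and from the proofs of Henckell's theorem by Place and Zeitoun~\cite{PZ16} and by van Gool and Steinberg~\cite{GS19m}. What we add is that whole systems of equations can be split. Moreover, as in Je\.z's recompression method for free monoids~\cite{Jez16}, their size stays bounded. So only finitely many systems ever arise, and it remains to test each of them for solvability in a free pro-$\bH$ group.

\subsection*{Organization of the paper}
Section~\ref{s:prelim} fixes terminology, and Section~\ref{s:statement} states the results precisely and draws some consequences. Section~\ref{s:split} constructs splittings. Section~\ref{s:terminal} treats the systems at which the induction stops. Parts (1) and (2) are proved in Section~\ref{s:main}, part (3) in Section~\ref{s:counter}, and part (4) in Section~\ref{s:aperiodic}.

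\section{Preliminaries}\label{s:prelim}
\subsection*{Basics}
General references are~\cite{Alm94,RS09}. Functions are written on the left, and $S^1$ is the semigroup $S$ with a new identity adjoined. We fix a variety of finite groups $\bH$. For a finite group $G$, let $K_\bH(G)$ be the least normal subgroup with quotient in $\bH$. Let $n_\bH$ be the exponent of $\bH$ if it is finite, and $0$ otherwise. An integer is a multiple of $n_\bH$ if and only if it is a multiple of every $m$ with $\Z/m\in\bH$. Our algorithms depend on $\bH$, and in particular may use $n_\bH$.

\begin{lemma}\label{l:rees}
Let $M\in\bHbar$, let $I,J$ be finite sets, and let $z_{ji}\in M$ for $j\in J$, $i\in I$. The Rees matrix semigroup $I\times M\times J$, with product $(i,m,j)(i',m',j')=(i,mz_{ji'}m',j')$, lies in $\bHbar$.
\end{lemma}
\begin{proof}
On a subgroup with identity $(i,m_0,j)$ the outer coordinates are constant. The map $(i,m,j)\mapsto mz_{ji}$ is a homomorphism from this subgroup to $M$. It is injective because $m=mz_{ji}m_0$.
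\end{proof}

\subsection*{Free profinite semigroups}
For a finite nonempty alphabet $A$, write $\widehat{A^+}$ for the free profinite semigroup, $F(A)$ for the free pro-$\bHbar$ semigroup, and $\FH(A)$ for the free pro-$\bH$ group. Let $\pi\colon F(A)\to\FH(A)$ be the projection. It maps the minimal ideal of $F(A)$ onto $\FH(A)$.

The semigroup $A^+$ is dense in $F(A)$ and consists of isolated points. The other elements are called \emph{infinite}; they form an ideal. Finite continuous quotients of $F(A)$ lie in $\bHbar$, and closed subgroups are pro-$\bH$. For $B\subseteq A$ we identify $F(B)$ with the closure of $B^+$, which is open in $F(A)$.

\begin{lemma}\label{l:cayley}
Let $u,v\in F(A)^1$.
\begin{enumerate}
\item If $ua=vb$ with $a,b\in A$, then $u=v$ and $a=b$.
\item If $uw=u$ with $w\in A^+$, then $n_\bH\neq0$ and $w$ is an $n_\bH$-th power of a word.
\end{enumerate}
\end{lemma}
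\begin{proof}
(1) Let $\phi$ be a continuous homomorphism from $F(A)^1$ to a monoid $M\in\bHbar$. Give $M\times A$ the product $(m,a)(m',a')=(m\phi(a)m',a')$. By Lemma~\ref{l:rees}, the homomorphism $A^+\to M\times A$ given by $sa\mapsto(\phi(s),a)$ extends continuously to $F(A)$. Hence $\phi(u)=\phi(v)$ and $a=b$, for every $\phi$.

(2) Write $w=r^j$ with $r$ primitive, and let $\Z/m\in\bH$. For a word $s$, let $c(s)\in\Z/m$ count the occurrences of $r$ in $s$. Identify two words of length at least $|r|$ if they have the same value of $c$ and the same prefix and suffix of length $|r|$. This gives a congruence on $A^+$. Every subgroup of the quotient embeds in a Rees matrix semigroup over $\Z/m$, so $c$ extends continuously to $F(A)$. Since $r$ is primitive, $c(sr^{j+1})=c(sr)+j$ for all words $s$, and hence for all $s\in F(A)^1$. Taking $s=ur^{j-1}$ gives $c(u)=c(u)+j$. So $m$ divides $j$.
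\end{proof}

\subsection*{Weights}
Let $T$ be a finite semigroup. A \emph{weighted alphabet} $(A,\mu)$ over $T$ assigns a nonempty set $\mu(a)\subseteq T$ to each letter. We extend $\mu$ to a homomorphism from $A^+$ to the power semigroup $2^T$. Let $R(\mu)$ be the set of all nonempty unions of members of $\mu(A^+)$; it is a subsemigroup of $2^T$.

For $w\in F(A)$, let $\mubar(w)$ be the set of $t\in T$ such that $w$ is a limit of words $u$ with $t\in\mu(u)$. Equivalently, $(w,t)$ lies in the closed subsemigroup of $F(A)\times T$ generated by the pairs $(a,s)$ with $s\in\mu(a)$. This is a form of the canonical relational morphism; compare~\cite{HRS10b}. We put $\mubar(1)=\{1\}\subseteq T^1$.

\begin{lemma}\label{l:weights}
Let $(A,\mu)$ and $(D,\nu)$ be weighted alphabets over $T$.
\begin{enumerate}
\item $\mubar$ agrees with $\mu$ on words, and $\mubar(v)\mubar(w)\subseteq\mubar(vw)$. For $Y\subseteq T$, the set $\{w\mid Y\subseteq\mubar(w)\}$ is closed.
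\item Each $w\in F(A)$ has a neighbourhood whose elements $w'$ satisfy $\mubar(w')\subseteq\mubar(w)$. Moreover, $\mubar(w)\in R(\mu)$.
\item If $h\colon F(D)\to F(A)$ is a continuous homomorphism and $\nu(d)\subseteq\mubar(h(d))$ for all $d\in D$, then $\nubar(w)\subseteq\mubar(h(w))$ for all $w\in F(D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Items (1) and (3) follow from the description of $\mubar$ by a closed subsemigroup. For (2), remove the closed sets $\{w'\mid t\in\mubar(w')\}$ with $t\notin\mubar(w)$. Then $\mubar(w)$ is the union of the $\mu(u)$ over the words $u$ that remain.
\end{proof}

\subsection*{Systems of equations}
A \emph{system} $E$ over $(A,\mu)$ consists of a finite set $X$ of variables, finitely many equations $L=L'$ whose \emph{sides} $L,L'$ lie in $(A\cup X)^+$, and a nonempty \emph{constraint} $Y_x\subseteq T$ for each $x\in X$. An \emph{assignment} is a map $\sigma\colon X\to F(A)$ such that $Y_x\subseteq\mubar(\sigma(x))$ for all $x$. We extend it to a homomorphism on $(A\cup X)^+$ fixing the letters.

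Let $\phi$ be a continuous homomorphism from $F(A)$ to a profinite semigroup. An assignment $\sigma$ is a \emph{solution modulo $\phi$} if $\phi\sigma(L)=\phi\sigma(L')$ for all equations. If $\phi$ is the identity, it is a \emph{solution}. The solutions modulo $\phi$ form a closed set. So, by compactness, $E$ is solvable if and only if it is solvable modulo every $\phi$ with finite image.

This covers regular constraints. Suppose that each $\sigma(x)$ is required to lie in the closure of a regular language $\mathcal L_x\subseteq A^+$. Choose $\gamma\colon A^+\to T$ recognizing all the $\mathcal L_x$, put $\mu(a)=\{\gamma(a)\}$, and try each choice of $Y_x=\{t_x\}$ with $t_x\in\gamma(\mathcal L_x)$. When $T$ is trivial, we say that $E$ has \emph{no constraints}.

We call $E$ \emph{graph-like} if each variable is always preceded by the same word. That is, if $x\in X$ and both $px$ and $qx$ are prefixes of sides, then $p=q$.

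\subsection*{Inevitable graphs}
Label each vertex and edge $g$ of a finite directed graph by a nonempty set $\ell(g)\subseteq T^1$. The labelling is \emph{$\V$-inevitable} if, for every relational morphism from $T$ to a semigroup $V\in\V$ (extended by relating $1$ to $1$), there are elements $v_g\in V^1$, each related to all of $\ell(g)$, such that $v_pv_e=v_q$ for every edge $e\colon p\to q$. The variety $\V$ is \emph{hyperdecidable} if inevitability is decidable. Pointlike sets are the case of one vertex and no edges.

Take $A=T$ and $\mu(t)=\{t\}$. By a standard compactness theorem~\cite{Alm99b}, \cite[Section~2]{HRS10b}, the labelling is $\bHbar$-inevitable if and only if the equations $x_px_e=x_q$ have a solution in $F(A)^1$ with $\ell(g)\subseteq\mubar(x_g)$. The variables with $1\in\ell(g)$ must have value $1$, and the others cannot. After erasing the former, we are left with an evident contradiction or with a graph-like system.

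\section{Solving equations over $\bHbar$}\label{s:statement}
\subsection*{Statement of the main results}
\begin{definition}
The variety $\bH$ has \emph{decidable equations} if there is an algorithm which, given finitely many elements of the free group on $A\cup X$, decides whether some map $X\to\FH(A)$ makes them all trivial.
\end{definition}

Equivalently, one can decide whether a given system of group equations is solvable in every $G\in\bH$ for all values of its coefficients.

\begin{theorem}\label{t:main}
Let $\bH$ be a variety of finite groups.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\bH$ has decidable membership;
\item $\bHbar$ is hyperdecidable;
\item solvability of graph-like systems is decidable.
\end{enumerate}
\item The following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
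\item $\bH$ has decidable equations;
\item solvability of systems with no constraints is decidable;
\item solvability of all systems is decidable.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:counter}
There is a variety of finite metabelian groups which has decidable membership but does not have decidable equations.
\end{theorem}

A \emph{$\kappa$-term} is built by multiplication and the operation $x\mapsto x^{\omega-1}$. A variety $\V$ is \emph{completely $\kappa$-reducible} if the following holds. Take finitely many equations between $\kappa$-terms over $A\cup X$, a continuous homomorphism $\gamma$ from $\widehat{A^+}$ to a finite semigroup, and a map $s\colon X\to\widehat{A^+}$ under which the equations become valid in $\V$. Then there is another such map $s'$, with $\gamma s'=\gamma s$, whose values are given by $\kappa$-terms over $A$. If in addition $\V$ is recursively enumerable and equality of $\kappa$-terms over $\V$ is decidable, then $\V$ is \emph{completely $\kappa$-tame}.

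\begin{theorem}\label{t:tame}
The variety $\bA$ is completely $\kappa$-tame.
\end{theorem}

\subsection*{Applications}
Stable pairs and triples are inevitable labellings of particular graphs~\cite{HRS10b}. Also, Almeida~\cite{Alm99b} proved that $\mathbf W*\V$ is decidable if $\V$ is hyperdecidable and the global of $\mathbf W$ is decidable and has finite vertex rank. Theorem~\ref{t:main}(a) therefore gives the following.

\begin{corollary}
If $\bH$ is decidable, then stable pairs and triples are decidable for $\bHbar$, and $\mathbf W*\bHbar$ is decidable for every $\mathbf W$ as above. In particular, this holds for the variety $\bH$ of finite solvable groups.
\end{corollary}

If $\bH$ is locally finite with computable free objects, then it has decidable equations by exhaustive search. If $\bH$ is a decidable variety of abelian groups, then equations are linear and are decided as in Proposition~\ref{p:unary} below; see also~\cite{DMS07}.

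\begin{corollary}
Solvability of finite systems of word equations with regular constraints is decidable over $\bHbar$ whenever $\bH$ is generated by a finite group or is a decidable variety of abelian groups.
\end{corollary}

The aperiodic case has a logical form. Equivalence under first order sentences of quantifier rank $k$ is a congruence on $A^+$ with finite aperiodic quotient, and every such congruence is refined by one of these.

\begin{corollary}
Given finitely many word equations and a regular language $\mathcal L_x$ for each variable, it is decidable whether for every $k$ there are words $u_x\in\mathcal L_x$ making the two sides of each equation satisfy the same first order sentences of quantifier rank $k$.
\end{corollary}

\section{Construction of splittings}\label{s:split}
In this section $(A,\mu)$ is a weighted alphabet and $A=B\sqcup C$ with $B,C\neq\emptyset$. We think of $B$ and $C$ as colours.

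\subsection*{Blocks}
Cut a nonempty word of coloured symbols wherever a symbol of colour $C$ is immediately followed by one of colour $B$. The resulting factors are its \emph{blocks}. Each block is $\beta\gamma$, with $\beta$ of colour $B$ and $\gamma$ of colour $C$, and we identify it with the pair $(\beta,\gamma)$. A block that is neither first nor last is \emph{inner}; both of its parts are nonempty.

Let $Q=F(B)\times F(C)$, and let $\delta\colon Q\to D$ be a continuous map to a finite set. For $w\in A^+$ with blocks $(\beta_0,\gamma_0),\dots,(\beta_k,\gamma_k)$, define
\[
\Phi(w)=\begin{cases}(\beta_0,\gamma_0)&\text{if }k=0,\\
\bigl(\beta_0,\ \gamma_0,\ \delta(\beta_1,\gamma_1)\cdots\delta(\beta_{k-1},\gamma_{k-1}),\ \beta_k,\ \gamma_k\bigr)&\text{if }k\geq1.\end{cases}
\]
The next lemma is a variant of the merge decomposition of~\cite{GS19m}.

\begin{lemma}\label{l:blocks}
The map $\Phi$ extends to a continuous map from $F(A)$ to
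\[\bigl(F(B)^1\times F(C)^1\bigr)\sqcup\bigl(F(B)^1\times F(C)^1\times F(D)^1\times F(B)^1\times F(C)^1\bigr).\]
\end{lemma}
\begin{proof}
Take continuous homomorphisms $\phi\colon F(A)^1\to M$ and $\psi\colon F(D)^1\to N$ to monoids in $\bHbar$, such that $\phi(w)$ determines the set of letters in $w$, and $\delta(\beta,\gamma)$ depends only on $\phi(\beta)$ and $\phi(\gamma)$. They may be chosen arbitrarily fine. For words, write $w\sim w'$ if $\Phi(w)$ and $\Phi(w')$ agree after applying $\psi$ to the entry in $F(D)^1$ and $\phi$ to the other entries. It suffices to show that $\sim$ is a congruence with quotient in $\bHbar$.

In a product $ww'$, the last block $(\beta,\gamma)$ of $w$ and the first block $(\beta',\gamma')$ of $w'$ stay separate if $\gamma$ and $\beta'$ are both nonempty. Otherwise they merge into $(\beta\beta',\gamma\gamma')$. Hence $\sim$ is a congruence, and it has finite index. The classes of words with at least two blocks form an ideal. This ideal embeds in a Rees matrix semigroup over $N$, whose index sets are the images of first and of last blocks. By Lemma~\ref{l:rees}, its subgroups lie in $\bH$.

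A subgroup outside the ideal consists of classes of words $w$ such that $ww$ has one block, that is, $w\in B^+\cup C^+$. On these words $\sim$ is the kernel of $\phi$, so the subgroup embeds in $M$.
\end{proof}

The length of the tuple $\Phi(w)$, its entries other than the middle one, and whether the middle entry is $1$, do not depend on $\delta$. Indeed, this is true for words.

\subsection*{Splitting a system}
\begin{definition}\label{d:split}
A \emph{splitting} of a system $E$ over $(A,\mu)$ consists of the following choices.
\begin{enumerate}[label=(S\arabic*)]
\item For each variable $x$, a \emph{pattern} $\hat x$, which is a word in new variables. It is either \emph{short}, namely $x_1$, $x_2$ or $x_1x_2$, or \emph{long}, namely $x_1x_2x_3x_4x_5$ with some or none of $x_1,x_3,x_5$ omitted. The variables $x_1,x_4$ have colour $B$, and $x_2,x_5$ have colour $C$. The \emph{middle} variable $x_3$ has no colour.
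\end{enumerate}
For $L\in(A\cup X)^+$, let $\hat L$ be obtained by replacing each variable by its pattern. Cut $\hat L$ into blocks, ignoring the middle variables; each of these then stands at a cut. Let $\mathcal I$ be the set of words that occur as an inner block of $\hat L$ for some side $L$.
\begin{enumerate}[label=(S\arabic*),resume]
\item A nonempty set $D$ with $|D|\leq|\mathcal I|+2^{|T|}$, and a map $\mathcal I\to D$ giving each inner block a \emph{name}. For each $d\in D$ we introduce variables $d_B$ and $d_C$, of colours $B$ and $C$.
\item Constraints for all new variables, such that $Y_x$ is contained in the product of the constraints along $\hat x$, and such that $Y_{d_B}\in R(\mu|_B)$ and $Y_{d_C}\in R(\mu|_C)$. We put $\nu(d)=Y_{d_B}Y_{d_C}$.
\end{enumerate}
For a side $L$, define a tuple $[L]$ of words. If $\hat L$ has a single block $(\beta,\gamma)$, then $[L]=(\beta,\gamma)$. Otherwise $[L]=(\beta,\gamma,L_D,\beta',\gamma')$. Here $(\beta,\gamma)$ and $(\beta',\gamma')$ are the first and last blocks, and $L_D$ is the part of $\hat L$ between them, with its middle variables kept and its inner blocks replaced by their names.

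We require, for each equation $L=L'$ of $E$, that $[L]$ and $[L']$ have the same length and have empty entries in the same places. The new equations are the following:
\begin{itemize}
\item for each equation $L=L'$, the equations between corresponding nonempty entries of $[L]$ and $[L']$;
\item for each $(\beta,\gamma)\in\mathcal I$ with name $d$, the equations $\beta=d_B$ and $\gamma=d_C$.
\end{itemize}
The variables and equations of colour $B$ form a system $E_B$ over $(B,\mu|_B)$. Those of colour $C$ form a system $E_C$ over $(C,\mu|_C)$. The middle variables and the equations $L_D=L'_D$ form a system $E_D$ over $(D,\nu)$. These three systems are the \emph{parts} of the splitting.
\end{definition}

The parts have no variables in common. Up to renaming, $E$ has finitely many splittings, and they can be listed.

\begin{proposition}\label{p:down}
If $E$ is solvable, then it has a splitting whose three parts are solvable.
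\end{proposition}
\begin{proof}
Let $\sigma$ be a solution. We construct solutions $\sigma_B,\sigma_C,\sigma_D$ along with the splitting. Let $\hat x$ be the product of those $x_i$ for which the $i$th entry of $\Phi(\sigma(x))$ is not $1$, and give $x_i$ this entry as its value. This is a pattern, since the corresponding assertion holds for words. The patterns and the values of the coloured variables do not depend on $\delta$, which we now choose.

For $(\beta,\gamma)\in Q$ put $\wt(\beta,\gamma)=\mubar(\beta)\mubar(\gamma)$. Each member of $\mathcal I$ evaluates to a point of $Q$, which we take as its name. Let $D\subseteq Q$ consist of these names, together with one point for each value of $\wt$. For $d=(\beta,\gamma)\in D$, put $\sigma_B(d_B)=\beta$ and $\sigma_C(d_C)=\gamma$.

By Lemma~\ref{l:weights}(2), each $q\in Q$ has a clopen neighbourhood $U_q$ on which $\wt$ is contained in $\wt(q)$. We may take the $U_d$ with $d\in D$ to be disjoint, and we let $\delta$ be $d$ on $U_d$. The rest of $Q$ is a finite disjoint union of clopen sets, each lying in some $U_q$. Send such a set to a point of $D$ with the same weight as $q$. Then $\delta\colon Q\to D$ is continuous, and
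\begin{equation}\label{e:delta}
\delta(d)=d\quad(d\in D),\qquad \wt(q)\subseteq\wt(\delta(q))\quad(q\in Q).
\end{equation}
This fixes the values $\sigma_D(x_3)$. As the constraint of a coloured variable take $\mubar$ of its value, so that $\nu(d)=\wt(d)$. As the constraint of a middle variable take $\nubar$ of its value.

We check (S3). The conditions on $Y_{d_B}$ and $Y_{d_C}$ hold by Lemma~\ref{l:weights}(2). Let $t\in Y_x$, and choose words $u_n\to\sigma(x)$ with $t\in\mu(u_n)$. For large $n$, the tuple $\Phi(u_n)$ has the same length and the same trivial entries as $\Phi(\sigma(x))$. If $\Phi(u_n)=(\beta_n,\gamma_n,m_n,\beta_n',\gamma_n')$, then \eqref{e:delta} gives
\[t\in\mu(\beta_n)\mu(\gamma_n)\nu(m_n)\mu(\beta_n')\mu(\gamma_n'),\]
with trivial entries omitted. By Lemmas~\ref{l:blocks} and~\ref{l:weights}(2), for large $n$ this set is contained in the product of the constraints along $\hat x$. The short case is the same.

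The equations $\beta=d_B$ and $\gamma=d_C$ hold by construction. For the others, note that $[L]$ makes sense for any $L\in(A\cup X)^+$ such that all inner blocks of $\hat L$ belong to $\mathcal I$. We claim that, for such $L$,
\begin{equation}\label{e:parse}
\Phi(\sigma(L))\text{ is the value of }[L]\text{ under }\sigma_B,\sigma_C,\sigma_D.
\end{equation}
Choose words $u_{x,n}\to\sigma(x)$ and substitute them into $L$. For large $n$, the blocks of the resulting word are obtained by evaluating the blocks of $\hat L$ at the entries of the tuples $\Phi(u_{x,n})$, and inserting the inner blocks of $u_{x,n}$ at each $x_3$. The value of an inner block of $\hat L$ converges to its name $d$, so its image under $\delta$ is eventually $\delta(d)=d$. Passing to the limit proves \eqref{e:parse}.

If $L=L'$ is an equation, then $\Phi(\sigma(L))=\Phi(\sigma(L'))$. A nonempty word never has value $1$. So \eqref{e:parse} gives both the requirement on $[L]$ and $[L']$ and the equations between their entries.
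\end{proof}

Conversely, fix a splitting and any assignments $\sigma_B,\sigma_C,\sigma_D$ of its parts. Define a continuous homomorphism
\[h\colon F(D)\to F(A),\qquad h(d)=\sigma_B(d_B)\sigma_C(d_C).\]
Let $\sigma(x)$ be the value of $\hat x$, computed with $\sigma_B$, $\sigma_C$ and $h\sigma_D$. We say that $\sigma$ is \emph{assembled} from the three assignments.

\begin{proposition}\label{p:up}
The map $\sigma$ is an assignment of $E$. If $\sigma_B,\sigma_C$ are solutions modulo $\phi$ and $\sigma_D$ is a solution modulo $\phi h$, then $\sigma$ is a solution modulo $\phi$.
\end{proposition}
\begin{proof}
We have $\nu(d)\subseteq\mubar(h(d))$, so the first claim follows from (S3) and Lemma~\ref{l:weights}(1),(3). For the second, the value of an inner block with name $d$ has the same image under $\phi$ as $h(d)$. Hence, if $[L]=(\beta,\gamma,L_D,\beta',\gamma')$, then
\[\phi\sigma(L)=\phi\bigl(\sigma_B(\beta)\,\sigma_C(\gamma)\,h\sigma_D(L_D)\,\sigma_B(\beta')\,\sigma_C(\gamma')\bigr).\]
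If $[L]$ has two entries, the same holds without the last three factors. Now use the equations between the entries of $[L]$ and $[L']$.
\end{proof}

The following observation drives both of our inductions.

\begin{lemma}\label{l:descent}
Write $R=R(\mu)$.
\begin{enumerate}
\item If $B=\{a\}$, then $R(\nu)\subseteq\mu(a)R$ and $h(F(D))\subseteq aF(A)$. If $C=\{a\}$, then $R(\nu)\subseteq R\mu(a)$ and $h(F(D))\subseteq F(A)a$.
\item If $\mu(a)R=R=R\mu(a)$ for all $a\in A$, then $\mu(A^+)$ is a group.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $B=\{a\}$. Then $Y_{d_B}$ is a union of positive powers of $\mu(a)$, so $\nu(d)\in\mu(a)R$. The set $\mu(a)R$ is closed under products and unions. Also $h(d)$ lies in the closed subsemigroup $aF(A)$. The other case is dual.

(2) Multiplication by $\mu(a)$ on either side permutes $R$. So the finite semigroup $\mu(A^+)$ is cancellative.
\end{proof}

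\subsection*{Bounding the size}
An occurrence of a variable in a word has a \emph{left joint} if it is not the first symbol, and a \emph{right joint} if it is not the last. Let $j(E)$ be the total number of joints, and $c(E)$ the total number of occurrences of letters, in the distinct sides of $E$. We call $E$ \emph{$N$-bounded} if
\[j(E)\leq N,\qquad c(E)\leq2N,\qquad |A|\leq2N+2^{|T|}.\]

\begin{proposition}\label{p:size}
If $E$ is $N$-bounded, then so are the parts of any splitting. If $E$ is graph-like, then so are the parts.
\end{proposition}
\begin{proof}
A side of $E_B$ is a variable $d_B$ or a maximal factor of colour $B$ in some $\hat L$. So $c(E_B)\leq c(E)$. Adjacent symbols of a pattern never have the same colour. Hence a variable with a left joint in such a factor is the first symbol of a pattern, and this pattern replaces an occurrence with a left joint in $L$. The same holds on the right, so $j(E_B)\leq j(E)$. The argument for $E_C$ is identical.

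If an occurrence of $x_3$ has a left joint in $L_D$, then the block containing the preceding $x_2$ is not the first block. So the corresponding occurrence of $x$ has a left joint in $L$. With the dual statement, this gives $j(E_D)\leq j(E)$.

Now count the occurrences of inner blocks in the words $\hat L$. At most $c(E)/2$ of them contain no variable, because an inner block has length at least two. Any other inner block contains the first or the last symbol of a pattern. As the block is inner, the occurrence replaced by that pattern has a left joint in the first case, and a right joint in the second. Distinct blocks give distinct joints. So there are at most $j(E)+c(E)/2\leq2N$ occurrences of inner blocks. Therefore $c(E_D)\leq2N$ and $|D|\leq2N+2^{|T|}$.

Finally, the word preceding an occurrence of $x_i$ in a side of one of the parts is determined by the prefix of $L$ that precedes the corresponding occurrence of $x$. The variables $d_B,d_C$ occur only as entire sides. This proves the second claim.
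\end{proof}

The number of variables is not yet bounded. To \emph{trim} a system, apply the following steps, in some fixed order, for as long as possible.
\begin{itemize}
\item Delete an equation $L=L$.
\item If distinct variables $x,y$ are sides and are linked by a chain of equations, replace $y$ by $x$ everywhere and replace $Y_x$ by $Y_x\cup Y_y$.
\item If two variables have the same constraint and occur in no equation, delete one of them.
\end{itemize}

\begin{lemma}\label{l:trim}
Let $E'$ be obtained by trimming $E$.
\begin{enumerate}
\item If $E$ is solvable, then so is $E'$. If $E'$ is solvable modulo $\phi$, then so is $E$.
\item If $E$ is $N$-bounded or graph-like, then so is $E'$.
\item Given $N$ and $T$, there are finitely many trimmed $N$-bounded systems up to renaming, and they can be listed.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), linked variables have equal values in a solution. Conversely, give each deleted variable the value of its partner. For (2), no step increases $j$ or $c$. In a graph-like system, a variable that is a side occurs only in first position, so identifying two such variables keeps the system graph-like.

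For (3), the sides that are not single variables have total length at most $j+c\leq3N$. In a trimmed system, each variable that is a side is equated to one of these sides, and distinct variables to distinct sides. At most $2^{|T|}$ variables occur in no equation. So the numbers of letters and variables, and the lengths of the sides, are bounded.
\end{proof}

\section{Terminal systems}\label{s:terminal}
We call $(A,\mu)$ \emph{terminal} if $|A|=1$ or $\mu(A^+)$ is a group. In the second case, a system over $(A,\mu)$ is a \emph{group system}.

\subsection*{Constraints become cosets}
Let $(A,\mu)$ be terminal. The minimal ideal $G$ of $\mu(A^+)$ is a group, and it contains $\mu(u)$ for all sufficiently long words $u$. Its identity $Z$ is central in $\mu(A^+)$. Put $K=K_\bH(G)$, and define a continuous surjection
\[\chi\colon\FH(A)\to G/K,\qquad\chi(a)=(\mu(a)Z)K.\]
A coset $\xi\in G/K$ is a family of subsets of $T$, so $\bigcup\xi\subseteq T$. Unions of $\bH$-kernels are also the basic operation in~\cite{GS19}.

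\begin{lemma}\label{l:coset}
If $w$ is infinite, or if $\mu(A^+)=G$, then $\mubar(w)\subseteq\bigcup\chi\pi(w)$. Equality holds if $w$ lies in the minimal ideal of $F(A)$.
\end{lemma}
\begin{proof}
Every word $u$ close enough to $w$ has $\mu(u)\in G$ and $\chi\pi(u)=\chi\pi(w)$, hence $\mu(u)\in\chi\pi(w)$. This gives the inclusion. It also shows that $\mubar(w)$ contains some member of $\chi\pi(w)$.

Let $\hat\mu\colon\widehat{A^+}\to\mu(A^+)$ and $p\colon\widehat{A^+}\to F(A)$ be the natural maps. A maximal subgroup $\Gamma$ of the minimal ideal of $\widehat{A^+}$ satisfies $\hat\mu(\Gamma)=G$. Let $\Lambda$ be the kernel of $p|_\Gamma$, and let $e$ be the identity of $p(\Gamma)$. As $p(\Gamma)$ is pro-$\bH$, we have $G/\hat\mu(\Lambda)\in\bH$, so $K\subseteq\hat\mu(\Lambda)$. Approximating $z\in\Lambda$ by words gives $\hat\mu(z)\subseteq\mubar(e)$. Thus $\bigcup K\subseteq\mubar(e)$.

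If $w$ lies in the minimal ideal, write $w=vev'$ with $v,v'$ infinite. Choose $g\in\chi\pi(v)$ and $g'\in\chi\pi(v')$ with $g\subseteq\mubar(v)$ and $g'\subseteq\mubar(v')$. Since $\pi(e)=1$, we get $\mubar(w)\supseteq g(\bigcup K)g'=\bigcup\chi\pi(w)$.
\end{proof}

Since $\pi$ maps the minimal ideal onto $\FH(A)$, we obtain the following.

\begin{corollary}\label{c:modpi}
A group system is solvable modulo $\pi$ if and only if its equations have a solution $g\colon X\to\FH(A)$ with $Y_x\subseteq\bigcup\chi(g(x))$ for all $x$.
\end{corollary}

\subsection*{One letter}
\begin{proposition}\label{p:unary}
If $\bH$ is decidable, then solvability of systems over one-letter alphabets is decidable.
\end{proposition}
\begin{proof}
Write $\Z_\bH=\FH(\{a\})$ additively, with generator $1$. The infinite elements of $F(\{a\})$ form its minimal ideal. This is a procyclic pro-$\bH$ group, which $\pi$ maps isomorphically onto $\Z_\bH$. The group $G/K$ is cyclic, of computable order $m$.

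Guess which variables have finite values $a^{k_x}$. The constraint on such a variable is an ultimately periodic condition on $k_x$. For each other variable guess its image in $G/K$, and check its constraint using Lemma~\ref{l:coset}. Its value is then $r_x+mz_x$, with $r_x$ a known integer and $z_x\in\Z_\bH$ arbitrary.

Reject the guess if some equation has exactly one infinite side. Equations with two finite sides are linear equations in the positive integers $k_x$. The others form a system $P\mathbf z=\mathbf b(\mathbf k)$ over $\Z_\bH$, where $P$ is an integer matrix and $\mathbf b$ is an integer affine function. By the Smith normal form, this system is solvable exactly when finitely many conditions $b(\mathbf k)\in d\Z_\bH$ hold, with $b$ integer affine and $d\geq0$.

For $d=0$ the condition says that $b(\mathbf k)\in n_\bH\Z$. For $d>0$ it says that $b(\mathbf k)\in d'\Z$, where $d'$ is the largest divisor of $d$ with $\Z/d'\in\bH$. We are left with a sentence of Presburger arithmetic.
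\end{proof}

\subsection*{Graph-like group systems}
Let $E$ be a graph-like group system. Form a graph whose vertices are the prefixes of the sides, together with the empty word. It has an edge labelled $s$ from $p$ to $ps$ whenever $s\in A\cup X$ and $ps$ is a vertex. It also has an edge labelled $1$ from $L$ to $L'$ for each equation $L=L'$. Since $E$ is graph-like, each variable labels at most one edge.

Let $\Gamma_0$ be obtained by deleting the edges labelled by variables. Edges may be traversed backwards, so a walk in $\Gamma_0$ has a label in the free group on $A$. Choose a spanning forest of $\Gamma_0$ and consider two conditions.
\begin{enumerate}[label=(G\arabic*)]
\item The label of each fundamental cycle is an $n_\bH$-th power in the free group. (For $n_\bH=0$, this means that it is trivial.)
\item The equations have a solution $\xi\colon X\to G/K$, with letters interpreted by $\chi$, such that $Y_x\subseteq\bigcup\xi(x)$ for all $x$.
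\end{enumerate}
Both are decidable if $\bH$ is.

\begin{proposition}\label{p:graphtest}
If $E$ is solvable, then \textup{(G1)} and \textup{(G2)} hold. If \textup{(G1)} and \textup{(G2)} hold, then $E$ is solvable modulo $\pi$.
\end{proposition}
\begin{proof}
Let $\sigma$ be a solution. Then $\xi=\chi\pi\sigma$ satisfies (G2), by Lemma~\ref{l:coset}. Also, $\sigma$ sends a closed walk in $\Gamma_0$ to a closed walk with the same label in the right Cayley graph of $F(A)^1$, the edges labelled $1$ being collapsed. Remove backtracking cyclically; this changes the label only by conjugation.

By Lemma~\ref{l:cayley}(1), at most one edge enters each vertex of the Cayley graph. So in the reduced walk a forward edge is never followed, even cyclically, by a backward edge. The walk is therefore empty or has all its edges in the same direction. Now (G1) follows from Lemma~\ref{l:cayley}(2).

Conversely, assume (G1) and (G2), and extend $\xi$ to words over $A\cup X$. In each component of $\Gamma_0$ choose a base vertex $p$ and an element $f(p)\in\FH(A)$ with $\chi f(p)=\xi(p)$. In the component of the empty word take $p=1$ and $f(1)=1$. By (G1), every closed walk in $\Gamma_0$ has trivial label in $\FH(A)$. So $f$ extends to all vertices in such a way that $f(q)=f(p)s$ for each edge of $\Gamma_0$ from $p$ to $q$ with label $s$. Then $\chi f=\xi$ on all vertices.

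If $x$ labels the edge from $p$ to $px$, put $g(x)=f(p)^{-1}f(px)$. If $x$ labels no edge, let $g(x)$ be any preimage of $\xi(x)$. By induction on length, $g(p)=f(p)$ for each vertex $p$. Hence $g$ satisfies the equations, and $\chi g=\xi$. Apply Corollary~\ref{c:modpi}.
\end{proof}

\subsection*{Arbitrary group systems}
To replace the coset conditions of Corollary~\ref{c:modpi} by equations, we use a theorem of Nikolov and Segal~\cite[Theorem~1.2]{NS12}: \emph{there is an integer $c_0$ such that, if $\{g_1,\dots,g_r\}$ is a symmetric generating set of a finite group $N$, then every element of $[N,N]$ is a product of $c_0r^3$ elements of the form $[z_1,g_1]\cdots[z_r,g_r]$ with $z_i\in N$.} It depends on the classification of finite simple groups, and is needed only for Theorem~\ref{t:main}(b).

\begin{proposition}\label{p:grouptest}
If $\bH$ has decidable equations, then $\bH$ has decidable membership, and it is decidable whether a group system is solvable modulo $\pi$.
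\end{proposition}
\begin{proof}
Let $\theta$ map the free group on $A$ onto a finite group $P$ of order $m$. Compute a symmetric generating set $g_1,\dots,g_r$ of $\ker\theta$. Let $\overline N$ be the closure of the image of $\ker\theta$ in $\FH(A)$. It is a normal subgroup, it contains all $m$-th powers, and $\FH(A)/\overline N\cong P/K_\bH(P)$. We claim that $\overline N$ is the set of all elements
\begin{equation}\label{e:NS}
\prod_{i=1}^r g_i^{k_i}y_i^m\cdot\prod_{l=1}^{c_0r^3}\prod_{i=1}^r[z_{il},g_i],\qquad 0\leq k_i<m,\quad y_i,z_{il}\in\FH(A).
\end{equation}
These elements lie in $\overline N$ and form a compact set. So it suffices to prove the reverse inclusion in each finite continuous quotient of $\FH(A)$. There the image $N$ of $\overline N$ is generated by the $g_i$. Each of its elements is a product of powers of $g_1,\dots,g_r$, in this order, times an element of $[N,N]$. The claim follows from the theorem of Nikolov and Segal.

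Thus, for a group word $w$, the condition $x\in w\overline N$ is a computable finite disjunction of equations with auxiliary variables. In particular we can decide whether $w\in\overline N$. This computes $K_\bH(P)$, and so decides whether $P\in\bH$.

Now take $P=G/K$ and let $\theta$ be given by $\chi$, so that $\overline N=\ker\chi$. By \eqref{e:NS}, the criterion of Corollary~\ref{c:modpi} becomes a finite disjunction of systems of equations over $\FH(A)$.
\end{proof}

\section{Proof of Main Theorem}\label{s:main}
\begin{proposition}\label{p:algorithm}
Let $\bH$ be decidable, and let $\mathcal C$ be either the class of all systems or the class of graph-like systems. Suppose that there is a decidable test on the group systems in $\mathcal C$ such that every solvable system passes it, and every system that passes it is solvable modulo $\pi$. Then solvability is decidable in $\mathcal C$.
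\end{proposition}
\begin{proof}
Given a system in $\mathcal C$, trim it and choose $N$ such that it is $N$-bounded. Let $\mathcal S$ be the finite set of trimmed $N$-bounded systems in $\mathcal C$ with the same semigroup $T$, up to renaming. By Proposition~\ref{p:size} and Lemma~\ref{l:trim}, the trimmed parts of any splitting of a member of $\mathcal S$ belong to $\mathcal S$.

Call $\mathcal W\subseteq\mathcal S$ \emph{safe} if every $E\in\mathcal W$, say over $(A,\mu)$, satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item If $|A|=1$, then $E$ is solvable.
\item If $E$ is a group system, then it passes the test.
\item For every partition $A=B\sqcup C$ into nonempty sets, $E$ has a splitting whose trimmed parts belong to $\mathcal W$.
\end{enumerate}
Safety is decidable, by Proposition~\ref{p:unary}. The solvable members of $\mathcal S$ form a safe set, by Proposition~\ref{p:down} and Lemma~\ref{l:trim}(1). It remains to show that every member of a safe set is solvable. The algorithm then searches for a safe set containing the given system.

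Let $\mathcal W$ be safe, let $E\in\mathcal W$ be over $(A,\mu)$, and let $\phi$ be a continuous homomorphism from $F(A)$ onto a finite semigroup $M$. Write $R=R(\mu)$. We show that $E$ is solvable modulo $\phi$, by induction on the pair $(|R|+|M|,\,|A|)$ in lexicographic order. By (i), we may assume that $|A|\geq2$.

\emph{Case 1: for all $a\in A$, we have $\mu(a)R=R=R\mu(a)$ and $\phi(a)M=M=M\phi(a)$.} By Lemma~\ref{l:descent}(2), $E$ is a group system. Likewise $M$ is cancellative, hence a group in $\bH$. So $\phi$ factors through $\pi$, and (ii) gives a solution modulo $\phi$.

\emph{Case 2: otherwise.} Suppose that $\mu(a)R\neq R$ or $\phi(a)M\neq M$ for some $a$, and take $B=\{a\}$. (If instead an equality fails for right multiplication, take $C=\{a\}$ and argue dually.) Choose a splitting as in (iii).

For $E_B$ and $E_C$, with the restrictions of $\phi$, the first parameter does not increase and the alphabet is smaller. By induction and Lemma~\ref{l:trim}(1), they have solutions $\sigma_B,\sigma_C$ modulo $\phi$. These determine $h$. By Lemma~\ref{l:descent}(1),
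\[|R(\nu)|+|\phi h(F(D))|\leq|\mu(a)R|+|\phi(a)M|<|R|+|M|.\]
So $E_D$ has a solution modulo $\phi h$, again by induction and Lemma~\ref{l:trim}(1). By Proposition~\ref{p:up}, $E$ is solvable modulo $\phi$.

As $\phi$ was arbitrary, $E$ is solvable by compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
(a) Propositions~\ref{p:graphtest} and~\ref{p:algorithm} show that (1) implies (3). We saw in Section~\ref{s:prelim} that (3) implies (2). Finally, (2) implies (1), because a finite group lies in $\bH$ exactly when none of its two-element subsets is $\bHbar$-pointlike.

(b) Propositions~\ref{p:grouptest} and~\ref{p:algorithm} show that (1) implies (3), and (2) is a special case of (3). Assume (2), and consider a system of group equations. Introduce, for each letter or variable $s$, a variable $s'$ and the equation $ss'=1$. We may then assume that every equation has the form $s_1\cdots s_k=1$ with $s_i\in A\cup X$. With a new variable $e$, form the system with no constraints that consists of $ee=e$ and the equations
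\[es_1es_2\cdots es_ke=e.\]
Applying $\pi$ to a solution of this system solves the group equations.

Conversely, let $g\colon X\to\FH(A)$ solve the group equations. Let $e$ be an idempotent of the minimal ideal of $F(A)$. Then $eF(A)e$ is a pro-$\bH$ group, so $a\mapsto eae$ extends to a continuous homomorphism $\lambda\colon\FH(A)\to eF(A)e$. The values $e$ and $\lambda g(x)$ solve the new system. Thus (2) implies (1).
\end{proof}

\section{A decidable variety with undecidable equations}\label{s:counter}
Metabelian groups were used in a similar spirit by Auinger and Steinberg~\cite{AS03}, to obtain a decidable variety with undecidable pointlikes.

\begin{proof}[Proof of Theorem~\ref{t:counter}]
Let $J$ be a recursively enumerable, nonrecursive set of primes. Write it as the union of a computable chain $J_1\subseteq J_2\subseteq\cdots$ of finite sets. For a finite group $P$, let $t(P)$ be the largest prime dividing $|P|$, with $t(P)=1$ if $P$ is trivial. Call $P$ \emph{good} if every prime dividing the order of $[P,P]$ lies in $J_{t(P)}$. Let $\bH$ consist of the finite metabelian groups all of whose subgroups are good. This class is decidable and closed under subgroups.

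If $P\leq G_1\times G_2$ has projections $P_1,P_2$, then $[P,P]\leq[P_1,P_1]\times[P_2,P_2]$ and $t(P_i)\leq t(P)$. So $\bH$ is closed under products. Let $P_0$ be a subgroup of a quotient of $G\in\bH$, and choose $P\leq G$ minimal among the subgroups mapping onto $P_0$. The kernel of $P\to P_0$ lies in the Frattini subgroup of $P$. Hence $|P|$ and $|P_0|$ have the same prime divisors, and $P_0$ is good because $P$ is. Thus $\bH$ is a variety.

For a prime $p$, consider the equation $x^p=[a,b]$. If $p\notin J$, then the derived subgroup of each group in $\bH$ has order prime to $p$. So every commutator is a $p$-th power, and the equation is solvable in $\FH(\{a,b\})$ by compactness.

If $p\in J$, choose a prime $q>p$ with $p\in J_q$, and let $W=\Z/p\wr\Z/q$. Each nonabelian subgroup of $W$ has order divisible by $q$, and its derived subgroup is a $p$-group. So $W\in\bH$. Choose $a,b\in W$ that do not commute. Then $[a,b]$ is a nontrivial element of the base group. But if $x^p$ lies in the base group, then so does $x$, and $x^p=1$. So the equation is not solvable in $W$, and hence not in $\FH(\{a,b\})$.

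An algorithm for equations would therefore decide $J$.
\end{proof}

\section{The aperiodic case and reducibility}\label{s:aperiodic}
From now on $\bH$ is trivial, so $F(A)$ is the free pro-aperiodic semigroup. In it we have $x^{\omega-1}=x^\omega=xx^\omega=\lim_kx^k$. Let $\Omega(A)\subseteq F(A)$ be the set of values of $\kappa$-terms over $A$.

For a weighted alphabet $(A,\mu)$, let $\mu^\kappa(w)$ be the set of $t\in T$ such that $(w,t)\in F(A)\times T$ is the value of a $\kappa$-term in the pairs $(a,s)$ with $s\in\mu(a)$. Then $\mu^\kappa(w)\subseteq\mubar(w)$, with equality for words, and $\mu^\kappa(v)\mu^\kappa(w)\subseteq\mu^\kappa(vw)$. Lemma~\ref{l:weights}(3) holds with $\mu^\kappa,\nu^\kappa$ in place of $\mubar,\nubar$, since continuous homomorphisms respect $\kappa$-terms.

An \emph{extended system} is a system together with finitely many \emph{power equations} $y=x^\omega$, where $x,y\in X$. A \emph{$\kappa$-solution} is a solution $\sigma$ with $Y_x\subseteq\mu^\kappa(\sigma(x))$ for all $x$. Its values lie in $\Omega(A)$, since constraints are nonempty. We shall prove the following.

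\begin{theorem}\label{t:kappa}
Every solvable extended system has a $\kappa$-solution.
\end{theorem}

We first treat terminal alphabets. The argument for item (1) below is taken from~\cite{ACZ17}.

\begin{lemma}\label{l:idem}
Let $(A,\mu)$ be a weighted alphabet.
\begin{enumerate}
\item If $U=U^2\subseteq\mu^\kappa(v)$, then $U\subseteq\mu^\kappa(v^\omega)$.
\item If $v\in\Omega(A)$, then $\mu^\kappa(v)$ contains a member of $\mu(A^+)$.
\item If $(A,\mu)$ is terminal, then there is an idempotent $e_0\in\Omega(A)$ such that $\mubar(w)\subseteq\mu^\kappa(ve_0v')$ for all infinite $w$ and all $v,v'\in\Omega(A)^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) As $U$ is a finite semigroup with $U^2=U$, each $t\in U$ is $sfs'$ with $s,f,s'\in U$ and $f$ idempotent. Then $(v,s)(v,f)^{\omega-1}(v,s')=(v^\omega,t)$.

(2) Use induction on a term for $v$. Letters and products are clear. If $g\in\mu(A^+)$ and $g\subseteq\mu^\kappa(v)$, choose $k$ with $g^k$ idempotent. Applying (1) to $v^k$ gives $g^k\subseteq\mu^\kappa(v^\omega)$.

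(3) Let $G$ and $Z$ be as in Section~\ref{s:terminal}, and let $U=\bigcup G$. For $g\in G$ choose a word $u_g$ with $\mu(u_g)=g$. As in (2), $Z\subseteq\mu^\kappa(u_g^\omega)$. Hence also $g=gZ\subseteq\mu^\kappa(u_gu_g^\omega)=\mu^\kappa(u_g^\omega)$. So the product $v_0$ of all the $u_g^\omega$ satisfies $U\subseteq\mu^\kappa(v_0)$. Since $U^2=U$, item (1) gives $U\subseteq\mu^\kappa(e_0)$ for $e_0=v_0^\omega$.

We have $gU=U=Ug$ for all $g\in\mu(A^+)$. So $U\subseteq\mu^\kappa(ve_0v')$, by (2). Finally, $\mubar(w)\subseteq U$ by Lemma~\ref{l:coset}.
\end{proof}

\begin{lemma}\label{l:kappaterminal}
Let $\sigma$ be a solution of an extended system over a terminal alphabet. Suppose that $\sigma(x)$ is infinite for each power equation $y=x^\omega$. Then the system has a $\kappa$-solution.
\end{lemma}
\begin{proof}
The finite prefixes of an infinite element $w$ determine a right-infinite word, its \emph{infinite prefix}. Let $P$ be the set of infinite prefixes of the infinite values that $\sigma$ gives to variables and sides. We construct $\lambda\colon P\to\Omega(A)^1$ such that
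\begin{equation}\label{e:lambda}
\lambda(\mathbf p)=u\lambda(\mathbf q)\quad\text{whenever }\mathbf p,\mathbf q\in P,\ u\in A^*\text{ and }\mathbf p=u\mathbf q.
\end{equation}
Having a common infinite suffix is an equivalence relation on $P$. In each class choose a suffix $\mathbf t$ common to all its members. If the class is ultimately periodic, take $\mathbf t=rrr\cdots$ with $r$ primitive. Write each member as $\mathbf p=v\mathbf t$. In the nonperiodic case $v$ is unique, and we put $\lambda(\mathbf p)=v$. In the periodic case two choices of $v$ differ by a power of $r$ on the right, and we put $\lambda(\mathbf p)=vr^\omega$. This is well defined, and \eqref{e:lambda} follows.

Construct $\rho$ dually from infinite suffixes. For a variable or side $L$ with infinite value, let $\lambda_L$ and $\rho_L$ be the elements attached to the infinite prefix and suffix of $\sigma(L)$.

Let $z_1,\dots,z_m$ list the elements $\rho_xu\lambda_y$, where $x,y$ are variables with infinite values, and $u$ is empty or is a finite value of a factor of a side. Starting from the idempotent $e_0$ of Lemma~\ref{l:idem}, put
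\[e_i=(e_{i-1}z_ie_{i-1})^\omega,\qquad e=e_m.\]
Such sequences of idempotents appear in~\cite{RZ00,AV03}. We have $e_ie_{i-1}=e_i=e_{i-1}e_i$, and so $e_iz_ie_i=e_i(e_{i-1}z_ie_{i-1})e_i=e_i$ by aperiodicity. Since $e=ee_i=e_ie$, it follows that $ez_ie=e$ for all $i$. Also $e=e_0e$.

Put $\sigma'(x)=\sigma(x)$ if this is a word, and $\sigma'(x)=\lambda_xe\rho_x$ otherwise. By Lemma~\ref{l:idem}(3), $Y_x\subseteq\mu^\kappa(\sigma'(x))$. Sides with finite values keep their values. Let $L$ be a side with infinite value, and let $x,y$ be the first and last variables with infinite values occurring in it. Let $u$ and $u'$ be the values of the part of $L$ before the first such occurrence and after the last. Then
\[\sigma'(L)=u\lambda_xe\rho_yu'=\lambda_Le\rho_L,\]
by the identities $ez_ie=e$, by \eqref{e:lambda} and by its dual. This depends only on $\sigma(L)$, so the word equations hold.

For a power equation $y=x^\omega$, the elements $\sigma(x)$ and $\sigma(y)$ have the same infinite prefix and suffix. So $\sigma'(y)=\sigma'(x)$. This element is idempotent, because $e\rho_x\lambda_xe=e$. Thus the power equations hold too.
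\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:kappa}]
We use lexicographic induction on the number of power equations, then $|R(\mu)|$, then $|A|$, for all $T$ at once. Let $\sigma$ be a solution of the extended system $E$. Whenever we introduce an auxiliary variable for an expression, its constraint is the largest one satisfied by the value of that expression.

\emph{Case 1: some power equation $y=x^\omega$ has $\sigma(x)=u\in A^+$.} Let $\eta\colon A^+\to T'$ recognize the language $u^+$. Pass to $T\times T'$, with weights $\mu_1(a)=\mu(a)\times\{\eta(a)\}$ and constraints $\overline{\mu_1}(\sigma(z))$ for $z\in X$. Replace the power equation by $x=u$ and $y=uy$. The new system is solved by $\sigma$, so by induction it has a $\kappa$-solution $\sigma'$.

The new constraint of $z$ projects onto $\mubar(\sigma(z))$, so $Y_z\subseteq\mu^\kappa(\sigma'(z))$. The new constraint of $y$ contains a pair with second coordinate in $\eta(u^+)$. Hence $\sigma'(y)$ lies in the closure of $u^+$, which is $u^+\cup\{u^\omega\}$. The equation $y=uy$ forces $\sigma'(y)=u^\omega$. So $\sigma'$ is a $\kappa$-solution of $E$.

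\emph{Case 2: Case 1 does not apply, and $(A,\mu)$ is terminal.} This is Lemma~\ref{l:kappaterminal}.

\emph{Case 3: $(A,\mu)$ is not terminal.} By Lemma~\ref{l:descent}, there is a partition $A=B\sqcup C$ for which every splitting has $|R(\nu)|<|R(\mu)|$.

We first prepare each power equation $y=x^\omega$. Replacing $x$ by an auxiliary variable equal to $xx$, we may assume that either $\sigma(x)\in F(B)\cup F(C)$ or $\Phi(\sigma(x))$ has five entries. We also add the word equation $y=xxyx$, which $\sigma$ satisfies. Now apply the construction of Proposition~\ref{p:down} to $\sigma$ and the word equations. It gives a splitting and solutions $\sigma_B,\sigma_C,\sigma_D$ of its parts. We distribute the power equations among the parts.

If $\sigma(x)\in F(B)$, then $\hat x=x_1$ and $\hat y=y_1$, and we add $y_1=x_1^\omega$ to $E_B$. If $\sigma(x)\in F(C)$, we add $y_2=x_2^\omega$ to $E_C$ in the same way.

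Otherwise $\hat x$ is long. Below, $x_3$ is to be omitted if it does not occur in $\hat x$. The word $\hat x\hat x$ has one or two inner blocks. They belong to $\mathcal I$, since $xxyx$ is a side; let $c\in D^+$ be the product of their names. By \eqref{e:parse}, the middle entry of $\Phi(\sigma(x)^k)$ is the value of $(x_3c)^{k-1}x_3$. Letting $k\to\infty$, we see that $\hat y$ is long and contains $y_3$, and that $\sigma_D$ satisfies
\begin{equation}\label{e:power}
y_3=(x_3c)^\omega x_3.
\end{equation}
Add \eqref{e:power} to $E_D$. With auxiliary variables, this takes word equations and one power equation.

Each of the three extended systems is solvable and has no more power equations than $E$. For $E_B$ and $E_C$, the second parameter does not increase and the alphabet is smaller. For $E_D$, the second parameter is smaller. So all three have $\kappa$-solutions $\sigma'_B,\sigma'_C,\sigma'_D$, by induction. Let $\sigma'$ be assembled from them, with associated homomorphism $h$.

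We have $\nu(d)\subseteq\mu^\kappa(h(d))$. So (S3) gives $Y_x\subseteq\mu^\kappa(\sigma'(x))$ for all $x$. The word equations hold by Proposition~\ref{p:up}. The power equations that were passed to $E_B$ and $E_C$ clearly hold.

Consider a power equation $y=x^\omega$ with $\hat x$ long. Because of the equation $y=xxyx$, the first blocks of $\hat x$ and $\hat y$ have the same value $p$ under $\sigma_B',\sigma_C'$, and their last blocks have the same value $s$. The equations for the inner blocks of $\hat x\hat x$ give $h(c)=sp$. Put $m=h\sigma'_D(x_3)$, or $m=1$ if $x_3$ is absent. Then $\sigma'(x)=pms$, and \eqref{e:power} gives
\[\sigma'(y)=p(msp)^\omega ms=(pms)^\omega pms=\sigma'(x)^\omega.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tame}]
The variety $\bA$ is decidable, and McCammond~\cite{McC01} proved that equality of $\kappa$-terms over $\bA$ is decidable. It remains to prove complete $\kappa$-reducibility.

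Let equations between $\kappa$-terms be given, together with $\gamma\colon\widehat{A^+}\to T$ and $s\colon X\to\widehat{A^+}$ as in Section~\ref{s:statement}. Put $\mu(a)=\{\gamma(a)\}$ and $Y_x=\{\gamma s(x)\}$. Introducing auxiliary variables for subterms turns the equations into an extended system, which is solved by the projection of $s$ to $F(A)$. By Theorem~\ref{t:kappa}, it has a $\kappa$-solution $\sigma'$. By the definition of $\mu^\kappa$, for each $x\in X$ there is a $\kappa$-term over $A$ with value $\sigma'(x)$ in $F(A)$ and value $\gamma s(x)$ in $T$. These terms define the required map $s'$.
\end{proof}

\end{document}
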